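\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Discrete-time gradient flows and submodular minimization on lattices and trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
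\maketitle

\begin{abstract}
We prove that a submodular function on a product of arbitrary finite lattices, given by an evaluation oracle, can be minimized in strongly polynomial time.
The proof uses a discrete-time gradient flow which contracts a non-Riemannian metric on the order complex of a lattice.
For modular lattices, it follows that the proximal operator on the associated CAT(0)-space can be computed exactly in polynomial time.
Products of trees behave in the opposite way: a single proximal step can require exponentially many evaluations, and so can the minimization of a $k$-submodular function with $k \ge 3$.
\end{abstract}

\section{Introduction}

The subject of this article is the cost of convex optimization on singular spaces.
The basic tool on a metric space $(X,d)$ is the \emph{proximal operator}
\begin{equation}\label{eq:J}
\sJ^f_{\tau}(x):=\argmin_{y \in X}\bigg\{ f(y)+\frac{d^2(x,y)}{2\tau} \bigg\}, \qquad \tau>0,
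\end{equation}
whose iterates form a discrete-time gradient flow.
Its theory in CAT(0)-spaces (see \cite{Ba,OP}) has entered combinatorial optimization through the orthoscheme complexes of modular lattices \cite{CCHO,HH}.
Outside the ``Riemannian'' setting, gradient flows of convex functions need not be contractive \cite{OS,Oh2}.
Ohta \cite{Oh1} singled this out as the main obstacle, and obtained contraction estimates with additive errors in Gromov hyperbolic spaces.
He also asked for a discrete theory \cite[\S 3.4(A)]{Oh1}, taking as models the convex functions on $\Z^n$, on graphs and on trees studied in \cite{Mu,Hi,Ko}.

Such estimates take the minimization in \eqref{eq:J} for granted.
On one finite tree or lattice, a function can be minimized by exhaustive search.
The problems of discrete convex analysis, however, have many variables and live on \emph{products} of these spaces.
There the basic question is whether a polynomial number of evaluations of $f$ is enough.
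We answer it for both lattices and trees, and the answers are opposite.

A function $f$ on a lattice $L$ is \emph{submodular} if
\begin{equation}\label{eq:sub}
f(x)+f(y) \ge f(x \wedge y)+f(x \vee y) \qquad \text{for all } x,y \in L.
\end{equation}
On $\{0,1\}^n$, and more generally on distributive lattices, such functions can be minimized in strongly polynomial time \cite{GLS,IFF,Sc}.
The same problem on $L^n$ for an arbitrary finite lattice $L$ arose from constraint satisfaction \cite{CCJK,KL}.
Krokhin and Larose \cite{KL} solved it for a class of lattices containing the pentagon.
For diamonds (modular lattices of rank two), Kuivinen \cite{Ku} found a pseudo-polynomial algorithm, and Fujishige, Kir\'aly, Makino, Takazawa and Tanigawa \cite{FKMTT} a polynomial one.
Linear programming handles every lattice when $f$ is presented as a sum of terms of bounded arity \cite{KTZ}, but this does not apply to an oracle.
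To our knowledge, the oracle problem has been open even for general modular lattices.
Our main result solves it for all finite lattices.

\begin{theorem}[Minimization on lattices]\label{th:main}
There is a deterministic algorithm which, given finite lattices $L_1,\dots,L_n$ by their order relations and an evaluation oracle for a submodular function $f:L_1 \times \cdots \times L_n \lra \Q$, finds a minimizer of $f$ in strongly polynomial time.
That is, the number of evaluations and arithmetic operations is bounded by a universal polynomial in
\[ N:=|L_1|+\cdots+|L_n|, \]
and all intermediate numbers have bit length polynomial in $N$ and in the maximal bit length of the values of $f$.
\end{theorem}

The lattices are part of the input, and no modularity is assumed.
We also obtain a min-max formula which extends that of Edmonds (Remark~\ref{rm:minmax}).

When $L$ is modular, its order complex $X(L)$ carries the orthoscheme metric $d_2$, which is CAT(0) \cite{CCHO}.
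The piecewise affine extension $\hat f$ of a submodular function is then convex \cite{Hi,HH}
(see Subsection~\ref{ssc:X} for the definitions).
In this setting the proximal point algorithm can be carried out exactly.

\begin{corollary}[Exact proximal steps]\label{cr:prox}
In Theorem~$\ref{th:main}$, suppose that $L=L_1 \times \cdots \times L_n$ is modular.
For a rational point $G \in X(L)$ and a rational number $\tau>0$, the unique point of $\sJ^{\hat f}_{\tau}(G)$ in $(X(L),d_2)$ can be computed in polynomial time, with $N^{O(1)}$ evaluations of $f$.
\end{corollary}

Theorem~\ref{th:main} rests on the following statement about a single lattice.
We write $\bot$ and $\top$ for the least and the greatest elements, and always assume $\bot \neq \top$.

\begin{theorem}[Slope filtration]\label{th:slope}
Let $\mu$ be a probability measure on a finite lattice $L$.
Then there are a chain $\bot=c_0<c_1<\cdots<c_m=\top$ and numbers $1 \ge s_1 \ge \cdots \ge s_m \ge 0$ such that
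\begin{equation}\label{eq:slope}
\sum_{x \in L}\mu(x)\big\{ u(x \wedge c_j)-u(x \wedge c_{j-1}) \big\} \ge s_j\big\{ u(c_j)-u(c_{j-1}) \big\}
\end{equation}
for all $j=1,\dots,m$ and all submodular functions $u:L \lra \R$.
\end{theorem}

This plays the role of the Harder--Narasimhan filtration \cite{HN}, whose usual construction needs a modular rank function (see \cite{Co} and Example~\ref{ex:slope}).
We construct it by a gradient flow instead.
We give $X(L)$ a metric of $\ell^{\infty}$-type.
Although this metric is non-Riemannian, the proximal operator of half the squared distance from a vertex has an explicit selection which contracts by the Hilbert space factor $(1+\tau)^{-1}$.
The cyclic proximal point algorithm therefore has a periodic orbit, and the filtration is a limit of these orbits as the step size tends to $0$.

Next, let $T$ be a locally finite rooted tree with edges of length $1$ and vertex set $V$.
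If the midpoint of $x,y \in V$ is a vertex, let both $x \sqcap y$ and $x \sqcup y$ be this vertex.
Otherwise it lies inside an edge, and we let $x \sqcap y$ be the parent end and $x \sqcup y$ the child end of that edge.
Following Kolmogorov \cite{Ko}, we call $f:V^n \lra \R$ \emph{strongly tree-submodular} if
\[ f(x)+f(y) \ge f(x \sqcap y)+f(x \sqcup y) \qquad \text{for all } x,y \in V^n, \]
where the operations act coordinatewise.
For a star with $k$ leaves rooted at its center, these are the \emph{$k$-submodular} functions of Huber and Kolmogorov \cite{HK}.
Kolmogorov gave a polynomial algorithm for finite trees in which every vertex has at most two children.
The other trees, and in particular the case $k \ge 3$, were left open in \cite{Ko,HK}.
We equip $T^n$ with the $\ell^2$-product metric, which is CAT(0).

\begin{theorem}[Lower bound on trees]\label{th:tree}
Suppose that a vertex $o$ of $T$ has at least three children, and let $n \ge 1$.
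There is a finite family $\mathcal{F}$ of convex $3\sqrt{n}$-Lipschitz functions on $T^n$, each attaining its minimum in $V^n$ and being integer-valued and strongly tree-submodular there, with the following property.
Fix one of these two tasks:
\begin{enumerate}[{\rm (i)}]
\item find a number which differs from $\min f$ by less than $n/10$;
\item for a given $\tau>0$, find a point at distance less than $\frac{1}{2}\sqrt{n}\min\{1,\tau/5\}$ from $\sJ^f_{\tau}(o,\dots,o)$.
\end{enumerate}
If a randomized algorithm evaluates $f$ at no more than $Q$ points of $T^n$ and performs this task with probability at least $2/3$ for every $f \in \mathcal{F}$, then
\[ Q \ge \frac{1}{3}\e^{2n/225}. \]
\end{theorem}

Thus Kolmogorov's condition on the tree is necessary as well as sufficient, and $k$-submodular functions can be minimized in oracle-polynomial time if and only if $k \le 2$.
Theorem~\ref{th:tree} also shows that there is no counterpart of the ellipsoid method based on function values for products of $0$-hyperbolic spaces
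(see \cite{CMB} for the related question on Riemannian manifolds).

Section~\ref{sc:pre} introduces the space $X(L)$ and recalls two algorithmic tools.
The proofs are given in Section~\ref{sc:proof}, which ends with some open problems.

\section{Preliminaries}\label{sc:pre}

Throughout, $\wedge$ and $\vee$ denote the meet and the join, and products of lattices are ordered coordinatewise.
A finite lattice is \emph{modular} if it is graded and its rank function satisfies
$\rk x+\rk y=\rk(x \wedge y)+\rk(x \vee y)$.

\subsection{The space of filtrations}\label{ssc:X}

\begin{definition}[Filtrations]
A \emph{filtration} of a finite lattice $L$ is a non-increasing, left-continuous step function $F:\R \lra L$ with $F(t)=\top$ for $t \le 0$ and $F(t)=\bot$ for $t>1$.
The set of filtrations is denoted by $X(L)$.
We identify $x \in L$ with the filtration which equals $x$ on $(0,1]$.
\end{definition}

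A filtration is described by its values $\bot=c_0<\cdots<c_m=\top$ and its jump points $1 \ge s_1>\cdots>s_m \ge 0$.
Here $F(s_j)=c_j$, and $F=c_{j-1}$ immediately to the right of $s_j$.
We call $F$ \emph{rational} if all $s_j$ are rational.
Pushing the Lebesgue measure on $(0,1]$ forward by $F$ identifies $X(L)$ with the set of probability measures supported on chains, that is, with the order complex of $L$.
The \emph{Lov\'asz extension} of $f:L \lra \R$ is $\hat f(F):=\int_0^1 f(F(t))\,dt$.

For $F,G \in X(L)$ and $a \in L$, put
\[ \xi_F(a):=\max\{ t \in [0,1] \mid F(t) \ge a \}, \qquad d(F,G):=\max_{a \in L}|\xi_F(a)-\xi_G(a)|. \]
For $L=\{0,1\}^n$ this gives the unit cube with the maximum norm.
Metrics of this type were studied for graded lattices by Haettel \cite{Ha}.
We need only the following facts.

\begin{lemma}\label{lm:X}
$(X(L),d)$ is a compact metric space of diameter at most $1$.
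For $r \ge 0$, we have $d(F,G) \le r$ if and only if
\begin{equation}\label{eq:inter}
F(t+r) \le G(t) \le F(t-r) \qquad \text{for all } t \in \R.
\end{equation}
\end{lemma}

\begin{proof}
For $a \neq \bot$ and $t \in \R$, we have $F(t) \ge a$ if and only if $t \le \xi_F(a)$.
This shows the second assertion, and also that $F \longmapsto \xi_F$ is injective.
Its image consists of all $\xi \in [0,1]^L$ with
\[ \xi(\bot)=1, \qquad \xi(a \vee b)=\min\{ \xi(a),\xi(b) \}, \]
because any such $\xi$ comes from $F(t):=\bigvee\{ a \mid \xi(a) \ge t \}$ (the empty join being $\bot$).
This is a closed subset of $[0,1]^L$.
\end{proof}

If $L$ is modular, the \emph{orthoscheme metric} is given by
\begin{equation}\label{eq:d2}
\begin{split}
d_2^2(F,G) &=\langle F,F \rangle-2\langle F,G \rangle+\langle G,G \rangle, \\
\langle F,G \rangle &:=\int_0^1\!\!\int_0^1 \rk\big( F(t) \wedge G(s) \big)\,ds\,dt.
\end{split}
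\end{equation}
Indeed, two maximal chains generate a distributive sublattice.
Its complex is an isometrically embedded Euclidean convex polytope, and \eqref{eq:d2} is the Euclidean distance there (see \cite[Chapter~7]{CCHO} and \cite{Co,HH}).
The metric $d_2$ appears only in Corollary~\ref{cr:prox}, whose proof uses nothing about it except \eqref{eq:d2}.

\subsection{Algorithmic tools}\label{ssc:tools}

Besides the polynomial-time solvability of linear programs, we use two classical results.
A \emph{separation oracle} for a point $p \in \{0,1\}^N$ receives $\mu \in \Q^N$.
It either confirms $\mu=p$, or returns $v \in \Q^N$ with $v \cdot p<v \cdot \mu$.
The bit length of $v$ is required to be bounded by a fixed polynomial in that of $\mu$.
The following is the case of a one-point polytope in \cite[Theorem~6.4.1]{GLS}.

\begin{theorem}[Gr\"otschel--Lov\'asz--Schrijver]\label{th:GLS}
Given $N$ and a separation oracle for $p \in \{0,1\}^N$, one can find $p$ deterministically in time polynomial in $N$.
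\end{theorem}

The second result is from \cite[\S 3]{FT}.

\begin{theorem}[Frank--Tardos]\label{th:FT}
Given $w \in \Q^N$ and a positive integer $M$, one can find $v \in \Z^N$ such that $\|v\|_{\infty} \le 2^{4N^3}M^{N(N+2)}$ and such that $v \cdot z$ and $w \cdot z$ have the same sign for all $z \in \Z^N$ with $\|z\|_1<M$.
The algorithm runs in polynomial time, and its number of arithmetic operations is polynomial in $N$ and $\log M$.
\end{theorem}

\section{Proofs of main results}\label{sc:proof}

\subsection{Proof of Theorem~\ref{th:slope}}\label{ssc:slope}

Let $L$ be any finite lattice.
For $x \in L$ and $h \in [0,1)$, define $\sP^x_h:X(L) \lra X(L)$ by
\begin{equation}\label{eq:P}
(\sP^x_h F)(t):=F\bigg( \frac{t}{1-h} \bigg) \vee \bigg( x \wedge F\bigg( \frac{t-h}{1-h} \bigg) \bigg).
\end{equation}
The right hand side is non-increasing and left-continuous in $t$.
It equals $\top$ for $t \le 0$ and $\bot$ for $t>1$, so it is a filtration.

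\begin{proposition}[Contraction]\label{pr:cont}
For all $F,G \in X(L)$, we have
\begin{align}
d(\sP^x_h F,\sP^x_h G) &\le (1-h)d(F,G), \label{eq:cont} \\
d(F,\sP^x_h F) &\le h\,d(F,x). \label{eq:move}
\end{align}
Moreover, if $h=\tau/(1+\tau)$ with $\tau>0$, then $\sP^x_h F \in \sJ^{\phi}_{\tau}(F)$ for $\phi:=d^2(x,\cdot)/2$.
\end{proposition}

\begin{proof}
The lattice operations are monotone.
Hence, if \eqref{eq:inter} holds for $F,G$ and $r$, then it holds for $\sP^x_h F,\sP^x_h G$ and $(1-h)r$.
This proves \eqref{eq:cont}.

Put $r:=d(F,x)$.
By Lemma~\ref{lm:X}, we have $F(t) \le x$ for $t>r$ and $F(t) \ge x$ for $t \le 1-r$.
For \eqref{eq:move} we must show
\[ F(t+hr) \le (\sP^x_h F)(t) \le F(t-hr). \]
This is clear for $t \notin (0,1]$.
Let $t \in (0,1]$ and set $t_+:=t/(1-h)$, $t_-:=(t-h)/(1-h)$, so that $t_- \le t \le t_+$.
If $t+hr \le r$, then $t_+-t=ht_+ \le hr$ and $F(t+hr) \le F(t_+)$.
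Otherwise, $F(t+hr) \le x \wedge F(t_-)$.
This gives the first inequality.
For the second, note that $F(t_+) \le F(t-hr)$.
If $t-hr \le 1-r$, then $x \le F(t-hr)$.
Otherwise, $t-t_-=h(1-t)/(1-h) \le hr$ and $F(t_-) \le F(t-hr)$.
In both cases $x \wedge F(t_-) \le F(t-hr)$, and \eqref{eq:move} follows.

Finally, $\sP^x_h x=x$ and \eqref{eq:cont} yield $d(\sP^x_h F,x) \le (1-h)r$.
Any $G$ with $d(F,G)=\rho$ satisfies
\[ \phi(G)+\frac{d^2(F,G)}{2\tau} \ge \frac{(r-\rho)^2}{2}+\frac{\rho^2}{2\tau}. \]
The right hand side is smallest at $\rho=hr$, and $G=\sP^x_h F$ achieves this smallest value.
\end{proof}

We now apply these maps cyclically, as is done to compute barycenters in CAT(0)-spaces \cite{Ba,OP}.

\begin{proof}[Proof of Theorem~$\ref{th:slope}$]
Write $L=\{x_1,\dots,x_q\}$.
For $h \in (0,1)$, put $h_k:=h\mu(x_k)$.
By \eqref{eq:cont}, the map $\sP^{x_q}_{h_q} \circ \cdots \circ \sP^{x_1}_{h_1}$ is a strict contraction of $X(L)$, and hence has a fixed point.
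Thus there are filtrations $F^h_0,\dots,F^h_q$ with
\begin{equation}\label{eq:cycle}
F^h_k=\sP^{x_k}_{h_k}F^h_{k-1} \quad (1 \le k \le q), \qquad F^h_q=F^h_0.
\end{equation}
By \eqref{eq:move}, $d(F^h_0,F^h_k) \le h$ for all $k$.
By compactness, along some sequence $h \to 0$ all the $F^h_k$ converge to one filtration $F$.
We shall show that the values $c_j$ and the jump points $s_j$ of $F$ satisfy \eqref{eq:slope}.

Fix $j$ and a submodular function $u$, and write $s:=s_j$, $a:=c_{j-1}$, $b:=c_j$.
Choose $\eta>0$ such that $F=b$ on $[s-4\eta,s]$ and $F=a$ on $(s,s+4\eta]$.
Put $\alpha:=s-2\eta$, $\beta:=s+2\eta$, and consider the local energy
\[ E(G):=\int_{\alpha}^{\beta}u\big( G(t) \big)\,dt. \]
If $d(F,G)<\eta$, then \eqref{eq:inter} implies
\begin{equation}\label{eq:ends}
G=b \ \text{ on } [\alpha-\eta,\alpha+\eta], \qquad G=a \ \text{ on } [\beta-\eta,\beta+\eta].
\end{equation}
It also implies $G(t)=F(t)$ for $t \in [\alpha,\beta]$ with $|t-s|>d(F,G)$.
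Therefore $E$ is continuous at $F$, where its value is
\begin{equation}\label{eq:EF}
E(F)=(s-\alpha)u(b)+(\beta-s)u(a).
\end{equation}

We estimate the change of $E$ in one step.
Let $d(F,G)<\eta$, $x \in L$ and $\ve \in [0,1)$, and set $H(t):=G(t/(1-\ve))$.
Since $H(t) \le H(t-\ve)$, the two elements $H(t)$ and $x \wedge H(t-\ve)$ have meet $x \wedge H(t)$.
Their join is $(\sP^x_{\ve}G)(t)$.
Hence
\begin{equation}\label{eq:point}
u\big( (\sP^x_{\ve}G)(t) \big) \le u\big( H(t) \big)+u\big( x \wedge H(t-\ve) \big)-u\big( x \wedge H(t) \big).
\end{equation}
If $\ve$ is small enough, depending only on $s$ and $\eta$, then \eqref{eq:ends} gives
\begin{align*}
\int_{\alpha}^{\beta}u\big( H(t) \big)\,dt
&=(1-\ve)\int_{\alpha/(1-\ve)}^{\beta/(1-\ve)}u\big( G(t) \big)\,dt \\
&=(1-\ve)E(G)+\ve\big\{ \beta u(a)-\alpha u(b) \big\}.
\end{align*}
For the same reason, the last two terms in \eqref{eq:point} integrate to
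\[ \int_{\alpha-\ve}^{\alpha}u\big( x \wedge H(t) \big)\,dt-\int_{\beta-\ve}^{\beta}u\big( x \wedge H(t) \big)\,dt
 =\ve\big\{ u(x \wedge b)-u(x \wedge a) \big\}. \]
We thus obtain
\[ E(\sP^x_{\ve}G)-E(G) \le \ve\big\{ u(x \wedge b)-u(x \wedge a)+\beta u(a)-\alpha u(b)-E(G) \big\}. \]

For small $h$ in our sequence, this applies to every step of \eqref{eq:cycle}.
The left hand sides add up to $0$, since the orbit is periodic.
Dividing by $h$, we find
\[ \sum_{k=1}^q \mu(x_k)\big\{ u(x_k \wedge b)-u(x_k \wedge a) \big\}
 \ge \sum_{k=1}^q \mu(x_k)E(F^h_{k-1})-\beta u(a)+\alpha u(b). \]
By \eqref{eq:EF}, the right hand side tends to $s\{u(b)-u(a)\}$ as $h \to 0$.
This proves \eqref{eq:slope}.
\end{proof}

\begin{example}\label{ex:slope}
\begin{enumerate}[(a)]
\item
Let $L$ be modular and put $\deg y:=\sum_x \mu(x)\rk(x \wedge y)$.
Taking $u=\pm\rk$ in \eqref{eq:slope} forces
\[ s_j=\frac{\deg c_j-\deg c_{j-1}}{\rk c_j-\rk c_{j-1}}, \]
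which is the slope in the sense of Harder and Narasimhan.
\item
Let $L$ be the diamond with three atoms, and let $\mu$ be uniform on the atoms.
By (a), a maximal chain would have slopes $1/3$ and $2/3$, which are in the wrong order.
The chain $\bot<\top$ works with $s_1=1/2$, as one sees by adding \eqref{eq:sub} over the three pairs of atoms.
So it is essential to allow chains which are not maximal.
\end{enumerate}
\end{example}

The limit procedure is needed only for existence.
Once a filtration is known to exist, it can be found directly.

\begin{lemma}\label{lm:find}
For rational $\mu$, a chain and rational numbers $s_j$ as in Theorem~$\ref{th:slope}$ can be computed in time polynomial in $|L|$ and the bit length of $\mu$.
\end{lemma}

\begin{proof}
For $a<b$, let $S(a,b)$ be the set of $s \in [0,1]$ such that \eqref{eq:slope} holds for all submodular $u$, with $(a,b,s)$ in place of $(c_{j-1},c_j,s_j)$.
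Denote by $(\delta_x)_{x \in L}$ the standard basis of $\R^L$.
By Farkas' lemma, $s \in [0,1]$ belongs to $S(a,b)$ if and only if
\[ \sum_{x \in L}\mu(x)(\delta_{x \wedge b}-\delta_{x \wedge a})-s(\delta_b-\delta_a)
 =\sum_{y,z \in L}\lambda_{yz}(\delta_y+\delta_z-\delta_{y \wedge z}-\delta_{y \vee z}) \]
for some $\lambda_{yz} \ge 0$.
This is a linear system in $(s,\lambda)$ of polynomial size.
Thus $S(a,b)$ is a closed interval, possibly empty, and linear programming finds its endpoints.

Put $\theta(\bot):=1$ and, going upwards in $L$, compute
\[ \theta(b):=\max\{ s \mid s \in S(a,b) \text{ and } s \le \theta(a) \text{ for some } a<b \}, \]
where $\max\emptyset:=-\infty$.
Each finite value $\theta(b)$ is $1$ or an endpoint of one of the intervals, so the bit lengths do not grow.
For the chain given by Theorem~\ref{th:slope}, induction shows $\theta(c_j) \ge s_j$.
In particular, $\theta(\top) \ge 0$.
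Tracing the maximizing elements $a$ back from $\top$ to $\bot$, we get the required chain, with the values of $\theta$ as slopes.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{ssc:main}

Let $L=L_1 \times \cdots \times L_n$, where one-element factors are discarded, and let $f$ be submodular on $L$.
We index the coordinates of $\R^N$ by the pairs $(i,a)$ with $a \in L_i$.
For $x \in L$, let $e_x \in \{0,1\}^N$ be the indicator vector of $\{(1,x_1),\dots,(n,x_n)\}$.
The convex hull $\Delta$ of these vectors is the set of all $\mu=(\mu_1,\dots,\mu_n)$ such that each $\mu_i$ is a probability measure on $L_i$.

Call a chain $C:\bot=y^0<y^1<\cdots<y^r=\top$ in $L$ \emph{simple} if, for each $k$, the points $y^{k-1}$ and $y^k$ differ in exactly one coordinate $i(k)$.
It need not be maximal, and $r<N$.
Let $a_k<b_k$ be the $i(k)$-th coordinates of $y^{k-1}$ and $y^k$.
For $z \in L_{i(k)}$, let $y^k[z]$ be the point $y^k$ with its $i(k)$-th coordinate replaced by $z$.
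The function $u_k(z):=f(y^k[z])$ is submodular on $L_{i(k)}$.
We define $w_C \in \R^N$ by
\[ w_C(i,z):=\sum_{k:\,i(k)=i}\big\{ u_k(z \wedge b_k)-u_k(z \wedge a_k) \big\}. \]
It is computed from at most $N^2$ values of $f$.
For $L=\{0,1\}^n$, it is the greedy vector of Edmonds \cite{Ed}.

\begin{lemma}\label{lm:minor}
For every simple chain $C$ and every $x \in L$, we have
\[ f(\bot)+w_C \cdot e_x \le f(x). \]
\end{lemma}

\begin{proof}
Fix $k$ and put $i:=i(k)$.
The points $x \wedge y^k$ and $y^k[x_i \wedge a_k]$ have meet $x \wedge y^{k-1}$ and join $y^k[x_i \wedge b_k]$.
Hence \eqref{eq:sub} gives
\[ f(x \wedge y^k)-f(x \wedge y^{k-1}) \ge u_k(x_i \wedge b_k)-u_k(x_i \wedge a_k). \]
Summing over $k$ proves the claim.
\end{proof}

Theorem~\ref{th:slope} provides an inequality in the other direction at any prescribed point of $\Delta$.

\begin{proposition}\label{pr:round}
For every $\mu \in \Delta$, there is a simple chain $C$ such that
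\begin{equation}\label{eq:round}
\min_{y \in C}f(y) \le f(\bot)+w_C \cdot \mu.
\end{equation}
For rational $\mu$, it can be computed without evaluating $f$, in time polynomial in $N$ and the bit length of $\mu$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{th:slope}, or Lemma~\ref{lm:find} in the rational case, to each $(L_i,\mu_i)$.
Merge the steps of the $n$ resulting chains into one list with non-increasing slopes $s_1 \ge \cdots \ge s_r$, keeping the order of the steps within each chain.
Performing these steps one after another, starting from $\bot$, gives a simple chain $C$ in $L$.
We apply \eqref{eq:slope} to the $k$-th step and the function $u_k$.
Since $u_k(b_k)=f(y^k)$ and $u_k(a_k)=f(y^{k-1})$, we obtain
\[ f(\bot)+w_C \cdot \mu \ge f(y^0)+\sum_{k=1}^r s_k\big\{ f(y^k)-f(y^{k-1}) \big\}
 =\sum_{k=0}^r (s_k-s_{k+1})f(y^k), \]
where $s_0:=1$ and $s_{r+1}:=0$.
The last sum is a convex combination of the values $f(y^k)$.
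\end{proof}

Fix a minimizer $x^*$ of $f$.
By Lemma~\ref{lm:minor} and \eqref{eq:round}, either $C$ contains a minimizer of $f$, or
\begin{equation}\label{eq:cut}
w_C \cdot e_{x^*} \le f(x^*)-f(\bot)<\min_{y \in C}f(y)-f(\bot) \le w_C \cdot \mu.
\end{equation}
This alternative is all that the ellipsoid method requires.
Such a use of the method is known as ``round-or-cut'' (see \cite{CFLP}).

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
We run the algorithm of Theorem~\ref{th:GLS}, and answer each of its queries $\mu \in \Q^N$ as follows.
\begin{enumerate}[(1)]
\item
If $\mu \notin \Delta$, return the outer normal of a violated defining constraint of $\Delta$.
\item
If $\mu \in \Delta$, compute $C$ by Proposition~\ref{pr:round}, record its elements, and compute $w_C$.
Let $D$ be the product of the denominators of the entries of $\mu$.
Return the vector $v$ given by Theorem~\ref{th:FT} for $w=w_C$ and $M=2nD+1$.
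\end{enumerate}
The bit length of the answer is bounded by a fixed polynomial in that of $\mu$, independently of $f$.
We stop when the algorithm halts, cannot proceed, or exceeds its polynomial time bound.
If it outputs a vector of the form $e_x$, we record $x$ as well.
Finally, we return a recorded point with the least value of $f$.

If some recorded chain contains a minimizer, the result is correct.
Suppose that none does.
Then \eqref{eq:cut} holds at each query of type (2).
Since $D(\mu-e_{x^*})$ is an integer vector of $\ell^1$-norm less than $M$, we have $v \cdot e_{x^*}<v \cdot \mu$.
The answers of type (1) separate $\mu$ from $e_{x^*}$ too.
Thus all our answers are those of a separation oracle for $e_{x^*}$.
The algorithm then outputs $e_{x^*}$ within its time bound, and the result is again correct.

The number and the bit lengths of the queries are polynomial in $N$, and hence so is the time spent on finding the chains.
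The values of $f$ enter only in the sums defining $w_C$, in Theorem~\ref{th:FT}, and in the final comparisons.
The algorithm is therefore strongly polynomial.
\end{proof}

\begin{remark}[Min-max formula]\label{rm:minmax}
Let $B(f)$ be the convex hull of the vectors $w_C$ over all simple chains $C$.
Then
\[ \min_L f=f(\bot)+\max_{w \in B(f)}\sum_{i=1}^n \min_{a \in L_i}w(i,a). \]
Indeed, the sum equals $\min_{\mu \in \Delta}w \cdot \mu$, so Lemma~\ref{lm:minor} gives ``$\ge$''.
After exchanging the maximum and the minimum by the minimax theorem, Proposition~\ref{pr:round} gives ``$\le$''.
By Carath\'eodory's theorem, the minimum value is certified by at most $N+1$ chains.
\end{remark}

\subsection{Proof of Corollary~\ref{cr:prox}}\label{ssc:prox}

We reduce the proximal step to a parametric minimization, following a familiar argument for set functions (see \cite{Bach}).
For $t \in [0,1]$ and $y \in L$, put
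\[ \psi_t(y):=f(y)+\frac{1}{\tau}\bigg\{ t\rk y-\int_0^1 \rk\big( y \wedge G(s) \big)\,ds \bigg\}. \]
Since $\langle F,F \rangle=2\int_0^1 t\rk F(t)\,dt$, it follows from \eqref{eq:d2} that
\begin{equation}\label{eq:psi}
\hat f(F)+\frac{d_2^2(G,F)}{2\tau}=\int_0^1 \psi_t\big( F(t) \big)\,dt+\frac{\langle G,G \rangle}{2\tau}.
\end{equation}
For $c \in L$, the function $y \longmapsto -\rk(y \wedge c)$ is submodular.
This follows from the modularity of $\rk$ and $(y \wedge c) \vee (z \wedge c) \le (y \vee z) \wedge c$.
Hence each $\psi_t$ is submodular, and for rational $t$ we can minimize it by Theorem~\ref{th:main}.

Let $t<t'$, and let $y$ and $y'$ minimize $\psi_t$ and $\psi_{t'}$, respectively.
Then
\begin{align*}
0 &\ge \psi_{t'}(y')-\psi_{t'}(y \wedge y') \ge \psi_{t'}(y \vee y')-\psi_{t'}(y) \\
&\ge \frac{t'-t}{\tau}\big\{ \rk(y \vee y')-\rk y \big\}.
\end{align*}
Thus $y' \le y$, that is, the minimizers are monotone in the parameter.

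We now use the parametric search of \cite{ES}, starting from minimizers $y,y'$ at the ends of $[t,t']=[0,1]$.
Since $\psi_t$ is affine in $t$, a point which is a minimizer at both ends of an interval is a minimizer throughout it.
So the interval is finished if $y=y'$.
Otherwise $y'<y$, and there is a unique $t'' \in [t,t']$ with $\psi_{t''}(y)=\psi_{t''}(y')$.
We minimize $\psi_{t''}$.
If its minimum is this common value, then $y$ is a minimizer on $[t,t'']$ and $y'$ is a minimizer on $[t'',t']$.
If not, then $t<t''<t'$ and the new minimizer $y''$ satisfies $y'<y''<y$.
In this case we repeat the procedure on the two subintervals.

Every chain in $L$ has at most $N$ elements, so the search ends after $O(N)$ minimizations.
Each $t''$ is determined by two values of $\psi_0$, two ranks and $\tau$, and thus has polynomial bit length.
We obtain a filtration $F$ such that $F(t)$ minimizes $\psi_t$ for all $t \in (0,1]$.
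By \eqref{eq:psi}, $F \in \sJ^{\hat f}_{\tau}(G)$.
For any $F' \in \sJ^{\hat f}_{\tau}(G)$, the point $F'(t)$ minimizes $\psi_t$ for almost all $t$.
The monotonicity of minimizers then gives $F'=F$ almost everywhere, and hence everywhere by left-continuity.
\qed

\subsection{Proof of Theorem~\ref{th:tree}}\label{ssc:tree}

We hide a random direction of descent behind a truncated sum.
Hiding a random set in this manner is a standard device for constrained submodular problems (see \cite{SF}).
Here it works without any constraint, because a guess among three branches is right less than half of the time.

Let $c_1,c_2,c_3$ be distinct children of $o$, and let $B_a$ be the component of $T \setminus \{o\}$ containing $c_a$.
Put $\rho_a(z):=d(o,z)$ for $z \in B_a$, and $\rho_a(z):=0$ otherwise.
This is the distance from the subtree $T \setminus B_a$, so it is convex.
Writing $t^+:=\max\{t,0\}$, we define
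\[ g(z):=d(o,z)+2\sum_{a=1}^3 \big( \rho_a(z)-1 \big)^+. \]
By checking the cases $z \in B_a$ and $z \notin B_a$ separately, we find
\[ g(z)-2\rho_a(z)=d(c_a,z)-1+2\sum_{b \neq a}\big( \rho_b(z)-1 \big)^+. \]
Hence $g$ and $g-2\rho_a$ are convex.
They are affine on each edge with slope at most $3$ in absolute value, and they are integer-valued on $V$.

Let $m:=\lfloor 2n/5 \rfloor$.
The family $\mathcal{F}$ consists of $f_0(x):=\sum_{i=1}^n g(x_i)$ and the functions
\begin{equation}\label{eq:fs}
f_{\sigma}(x):=\sum_{i=1}^n \big\{ g(x_i)-2\rho_{\sigma_i}(x_i) \big\}+2\max_{|I|=m}\sum_{i \in I}\rho_{\sigma_i}(x_i),
\qquad \sigma \in \{1,2,3\}^n,
\end{equation}
where $I$ runs over subsets of $\{1,\dots,n\}$.
Each $f_{\sigma}$ is a maximum of sums whose $i$-th term is either $g(x_i)$ or $g(x_i)-2\rho_{\sigma_i}(x_i)$.
Thus all members of $\mathcal{F}$ are convex, $3\sqrt{n}$-Lipschitz, and integer-valued on $V^n$.

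To verify the strong tree-submodularity, let $z \in T^n$ be the midpoint of $x,y \in V^n$.
By convexity, it suffices to show
\begin{equation}\label{eq:mid}
f(x \sqcap y)+f(x \sqcup y)=2f(z) \qquad \text{for } f \in \mathcal{F}.
\end{equation}
This identity holds for $f_0$ and for the first sum in \eqref{eq:fs}, since their terms are affine on edges.
Put $t_i:=\rho_{\sigma_i}(z_i) \in \frac{1}{2}\Z$.
Because $c_{\sigma_i}$ is a child of $o$, we have
\[ \rho_{\sigma_i}(x_i \sqcap y_i)=\lfloor t_i \rfloor, \qquad \rho_{\sigma_i}(x_i \sqcup y_i)=\lceil t_i \rceil. \]
A set $I$ indexing $m$ largest entries of $(t_i)$ also indexes $m$ largest entries of $(\lfloor t_i \rfloor)$ and of $(\lceil t_i \rceil)$.
As $\lfloor t_i \rfloor+\lceil t_i \rceil=2t_i$, the identity holds for the maximum in \eqref{eq:fs} as well.
This proves \eqref{eq:mid}.

Next we determine the minima and the proximal points.
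Write $\mathbf{o}:=(o,\dots,o)$.
Clearly $\min f_0=f_0(\mathbf{o})=0$ and $\sJ^{f_0}_{\tau}(\mathbf{o})=\{\mathbf{o}\}$.
Put $\kappa:=1-2m/n \in [1/5,1]$.
Bounding the maximum in \eqref{eq:fs} from below by the average over $I$, we get
\[ f_{\sigma}(x) \ge \sum_{i=1}^n \big\{ g(x_i)-(1+\kappa)\rho_{\sigma_i}(x_i) \big\}, \]
with equality when all the numbers $\rho_{\sigma_i}(x_i)$ coincide.
The $i$-th term is nonnegative if $x_i \notin B_{\sigma_i}$.
It equals $-\kappa t+2(t-1)^+$ if $x_i \in B_{\sigma_i}$ and $d(o,x_i)=t$.
Therefore
\[ \min f_{\sigma}=f_{\sigma}(c_{\sigma_1},\dots,c_{\sigma_n})=-\kappa n \le -\frac{n}{5}. \]
After adding $d^2(o,x_i)/(2\tau)$, the $i$-th term is minimized exactly at the point of $B_{\sigma_i}$ with $t=\min\{1,\kappa\tau\}$.
Hence $\sJ^{f_{\sigma}}_{\tau}(\mathbf{o})$ is a single point, at distance at least $\sqrt{n}\min\{1,\tau/5\}$ from $\mathbf{o}$.
It follows that, in either task, no output is correct for both $f_0$ and some $f_{\sigma}$.

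Finally, choose $\sigma$ uniformly at random and fix $x \in T^n$.
If $x_i \in B_{\sigma_i}$ for at most $m$ indices $i$, then the maximum in \eqref{eq:fs} equals $\sum_i \rho_{\sigma_i}(x_i)$, and so $f_{\sigma}(x)=f_0(x)$.
The events $\{x_i \in B_{\sigma_i}\}$ are independent, and each has probability at most $1/3$.
Hoeffding's inequality gives
\[ \mathbb{P}\big[ f_{\sigma}(x) \neq f_0(x) \big] \le \exp\bigg( -2n\Big( \frac{2}{5}-\frac{1}{3} \Big)^2 \bigg)=\e^{-2n/225}. \]
Run the algorithm on $f_0$ and on $f_{\sigma}$ with the same internal randomness.
The points queried in the first run do not depend on $\sigma$.
Hence the two runs differ with probability at most $Q\e^{-2n/225}$.
On the other hand, both runs succeed with probability at least $1/3$, and then their outputs differ.
We conclude that $Q\e^{-2n/225} \ge 1/3$.
\qed

\subsection{Further problems}

\begin{enumerate}[(A)]
\item
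Our algorithm relies on the ellipsoid method, and we have not tried to optimize its exponent.
Is there a combinatorial algorithm in the spirit of \cite{IFF,Sc}?
The formula in Remark~\ref{rm:minmax} suggests maintaining a convex combination of the vectors $w_C$.

\item
Submodular functions on modular semilattices \cite{Hi} include those on modular lattices as well as $k$-submodular functions.
Thus both behaviors found in this article occur among them.
Which finite modular semilattices admit a polynomial algorithm on their powers?

\item
Theorem~\ref{th:tree} applies to the Cayley graph of a free group of rank two.
Hence midpoint convexity in many variables is not enough for efficient minimization on hyperbolic groups, in the oracle model.
It remains to be seen whether lattices attached to a hyperbolic graph provide a tractable notion of convexity that is rich enough for the discrete theory proposed in \cite{Oh1}.
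\end{enumerate}

\end{document}
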